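\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newenvironment{Proof}[1][]{\par\noindent{\bf Proof#1:} }{\hfill$\Box$\par\medskip}

\begin{document}
\title{Stable Nonlinear Approximation and\\ the Uniform Approximation Property of $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a Hilbert space, the entropy numbers of a compact set determine how well it can be approximated with a Lipschitz encoder and a Lipschitz decoder. We show that this principle fails, by an almost exponential margin, in every $L_p$ with $p\ne2$. The reason is a new lower bound for the uniform approximation property: $L_p$ has $n$ dimensional subspaces on which an operator of bounded norm cannot be the identity unless its rank exceeds $\exp(n^{c/\ln\ln n})$. In the opposite direction, we show that in every Banach space the accuracy of the $n$-th entropy number is reached with about $n^3$ parameters and Lipschitz constants of order $\sqrt n$. This order is optimal up to a logarithm.
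\end{abstract}

\section{Introduction}

A nonlinear method of approximation in a real Banach space $X$ can be described by an encoder $a$, which assigns $m$ parameters to a target $f$, and a decoder $M$, which builds an approximation from them. Cohen, DeVore, Petrova and Wojtaszczyk \cite{CDPW} call such a method stable when both maps are Lipschitz. For a compact set $K\subset X$ and $\gamma\ge1$, they define the {\it stable manifold width}
\begin{equation}
\delta^*_{m,\gamma}(K)_X:=\inf_{a,M,\|\cdot\|_Y}\ \sup_{f\in K}\|f-M(a(f))\|_X .
\end{equation}
Here $\|\cdot\|_Y$ ranges over all norms on $\R^m$, and $a:K\to\R^m$, $M:\R^m\to X$ range over all $\gamma$ Lipschitz maps. Asking that $a$ be $\gamma$ Lipschitz on all of $X$ gives the larger width $\bar\delta_{m,\gamma}(K)_X$. By rescaling, only the product of the two Lipschitz constants matters.

The natural benchmark for these widths is the entropy number $\e_n(K)_X$, the infimum of the radii for which $2^n$ balls cover $K$. It is proved in \cite{CDPW} that an algebraic rate of decay of the stable widths forces the same rate for the entropy numbers, and that in a Hilbert space $H$ there is a converse,
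\begin{equation}\label{hilbert}
\bar\delta_{26n,2}(K)_H\le3\e_n(K)_H .
\end{equation}
For a general Banach space, the comparison obtained there is much weaker:
\begin{equation}\label{old}
\bar\delta_{26n,\gamma}(K)_X\le Cn^{5/2}\e_n(K)_X,\qquad\gamma=Cn^{5/4}.
\end{equation}
Some loss is unavoidable in spaces without the bounded approximation property, but this does not explain what happens in the classical spaces. Finding the right form of \eqref{hilbert} outside Hilbert space is singled out in \cite{CDPW} as a central problem. We study it in the following form.

\medskip\noindent
{\bf Question:} {\it Does entropy control stable approximation when the error is measured in $L_p$? If it does not, how much stability must be given up to restore this control?}
\medskip

The answer to the first part is negative for every $p\ne2$. In \S\ref{S:widths} we order the Walsh functions in a sequence $(W_k)$ and consider the model classes
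\begin{equation}\label{Ks}
K_s:=\Big\{\sum_{k\ge1}b_kW_k:\ |b_k|\le k^{-s-1}\Big\},\qquad s>0.
\end{equation}
Their entropy numbers and Kolmogorov widths are $O(n^{-s})$ in every $L_p$, and so are their stable widths in $L_2$. Yet for each $p\ne2$ and each fixed $\gamma$,
\begin{equation}\label{curse}
\delta^*_{m,\gamma}(K_s)_{L_p}\ge(\ln m)^{-C\ln\ln\ln m}\qquad\text{for all large }m.
\end{equation}
No algebraic rate is possible even if $\gamma$ is allowed to grow like $m^{o(1)}$.

The proof rests on a result about linear operators, which is the subject of \S\ref{S:linear}. Let $k_p(n,\lambda)$ be the least $k$ such that every $n$ dimensional subspace of $L_p$ is fixed pointwise by some operator on $L_p$ of norm at most $\lambda$ and rank at most $k$. The finiteness of this function is the uniform approximation property of Pe{\l}czy\'nski and Rosenthal \cite{PR}. Lower bounds of exponential type at the endpoint $p=1$ go back to Figiel, Johnson and Schechtman \cite{FJS}. For $1<p<\infty$, $p\ne2$, Bourgain \cite{B} used multipliers on the Cantor group to show that $k_p$ has no polynomial bound, and he also gave an exponential upper bound. We prove that, for fixed $\lambda$ and large $n$,
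\begin{equation}\label{uap}
k_p(n,\lambda)\ge\exp\big(n^{c/\ln\ln n}\big),\qquad c=c(p)>0.
\end{equation}
To our knowledge, this is the first lower bound in the reflexive range that comes close to exponential type.

We use Bourgain's setting of multipliers, but our sets of characters are generated by products of matrices over a finite field. Comparing normalized traces along a chain is an idea of Enflo \cite{E}. A rigidity of multipliers caused by incidence structures over finite rings appears, for Schur multipliers, in the work of Lafforgue and de la Salle \cite{LS}. To pass from \eqref{uap} to nonlinear maps we average derivatives over a cube, as in Godefroy--Kalton \cite{GK} and Godefroy--Ozawa \cite{GO}.

In \S\ref{S:upper} we turn to the second part of the question. Apart from a logarithmic factor in the number of parameters, we show that in every Banach space
\begin{equation}\label{new}
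\bar\delta_{Cn^3,\gamma}(K)_X\le C\e_n(K)_X,\qquad
\bar\delta_{26n,\gamma}(K)_X\le Cn\,\e_n(K)_X,\qquad\gamma=C\sqrt n .
\end{equation}
The first inequality has no loss of accuracy, and the second lowers both exponents in \eqref{old}. A theorem of Naor \cite{N} shows that the exponent $1/2$ of $\gamma$ is optimal. Together, the results locate the threshold: algebraic decay of entropy always implies algebraic decay of the stable widths when $\gamma$ grows like a positive power of $m$, and in $L_p$, $p\ne2$, it does not when $\gamma=m^{o(1)}$.

\section{Operators of small rank on $L_p$}\label{S:linear}

Throughout, $L_p=L_p[0,1]$ with $1\le p\le\infty$, and $\langle f,g\rangle=\int_0^1fg$. Let $X_D$ be the space of functions that are constant on the dyadic intervals of length $2^{-D}$. The conditional expectation $P_D$ onto $X_D$ has norm one on every $L_p$. We label the intervals by their binary digits $x\in\F_2^D$. The Walsh functions $w_\xi(x)=(-1)^{\xi\cdot x}$, $\xi\in\F_2^D$, are then an orthonormal basis of $X_D$.

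\subsection{A lower bound for the rank}

For an integer $r\ge2$, put $c_r:=1/(10r^3)$. We call a pair $(n,\lambda)$ {\it $r$-admissible} if $n\ge32$ is an integer, $\lambda\ge1$, and $\lambda\ln n\le n^{c_r}$. For such a pair we write
\begin{equation}\label{R}
\theta:=\lambda\ln n,\qquad u:=\frac{\ln n}{\ln\theta},\qquad R_r(n,\lambda):=\theta^{\exp(c_ru)}.
\end{equation}
Note that $\theta\ge3$ and $u\ge10r^3$.

\begin{theorem}\label{T:trace}
Let $(n,\lambda)$ be $r$-admissible. There are an integer $D$ and a probability measure $\mu$ on $\F_2^D$, supported on at most $n$ points, with the following property. If $|1/p-1/2|\ge1/r$ and $T:X_D\to X_D$ is a linear operator with $\|T\|_{L_p\to L_p}\le\lambda$ and $\rank T\le R_r(n,\lambda)$, then
\begin{equation}\label{half}
\sum_\xi\mu(\xi)\langle Tw_\xi,w_\xi\rangle\le\frac12 .
\end{equation}
\end{theorem}

The proof uses only one property of the diagonal of $T$. Fix $1\le p<2$ and $\lambda\ge1$, and let $\Gamma$ be a finite vector space over $\F_2$. We call a function $\phi:\Gamma\to[-\lambda,\lambda]$ {\it tame} if, for every finite $\F_2$ vector space $\Gamma'$ and every additive map $h:\Gamma'\to\Gamma$, the expansion of $\phi\circ h$ in the characters of $\Gamma'$ satisfies
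\begin{equation}\label{tame}
\phi\circ h=\sum_\chi k(\chi)\,\chi,\qquad\Big(\sum_\chi|k(\chi)|^p\Big)^{1/p}\le\lambda .
\end{equation}
By definition, composing a tame function with an additive map gives a tame function. We need two lemmas, which are proved in the next subsection.

\begin{lemma}\label{L:tame}
If $T:X_D\to X_D$ has norm at most $\lambda$ on $L_p$, then $\phi(\xi):=\langle Tw_\xi,w_\xi\rangle$ is tame on $\F_2^D$.
\end{lemma}

\begin{lemma}\label{L:step}
Let $1/p-1/2\ge1/r$, let $\F$ be the field with $q$ elements, where $q$ is a power of two, and let $t\ge1$. Let
$$
A\in\F^{r\times(r-1)},\qquad Y\in\F^{(r-1)\times t},\qquad Z\in\F^{r\times t}
$$
be independent, uniformly distributed matrices. Then every tame function $\phi$ on $\F^{r\times t}$ satisfies
$$
|\E\phi(AY)-\E\phi(Z)|\le10\lambda/q .
$$
\end{lemma}

Lemma \ref{L:step} replaces an average over a space of dimension $rt$ by averages over spaces of dimension $(r-1)t$. The essential point is that neither the error nor the number of choices of $A$ depends on $t$, so the step can be iterated cheaply.

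\medskip
\begin{Proof}[ of Theorem \ref{T:trace}]
Let $q$ be the power of two with $40\theta\le q<80\theta$, let $\F$ be the field with $q$ elements, and put
$$
L:=\Big\lfloor\frac{\ln n}{r^2\ln q}\Big\rfloor-1 .
$$
Since $\theta\ge3$, we have $q\le\theta^5$. Since also $u\ge20r^2$,
\begin{equation}\label{L}
\frac{u}{10r^2}\le\frac{u}{5r^2}-2\le L\le\ln n .
\end{equation}
Define $t_0:=r$ and $t_{j+1}:=\lfloor rt_j/(r-1)\rfloor$. Then
$$
t_{j+1}-(r-1)\ge\frac r{r-1}\big(t_j-(r-1)\big),
$$
and so $t_j\ge(r/(r-1))^j\ge e^{j/r}$. Let $\Gamma_j:=\F^{r\times t_j}$. Because $(r-1)t_{j+1}\le rt_j$, we can fix surjective linear maps
$$
\pi_j:\Gamma_j\to\F^{(r-1)\times t_{j+1}} .
$$
Let $\xi_0\in\Gamma_0$ and $A_0,\dots,A_{L-1}\in\F^{r\times(r-1)}$ be independent and uniformly distributed, and set
$$
\xi_{j+1}:=A_j\,\pi_j(\xi_j)\in\Gamma_{j+1},\qquad 0\le j<L .
$$
We identify the additive group $\Gamma_L$ with $\F_2^D$ and take $\mu$ to be the distribution of $\xi_L$. Its support has at most $q^{r^2(L+1)}\le n$ points. On the other hand, \eqref{L} gives $t_L\ge\exp(c_ru)$, so that
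\begin{equation}\label{big}
2^D=q^{rt_L}\ge q\cdot q^{t_L}\ge q\,R_r(n,\lambda).
\end{equation}

Now let $p$ and $T$ be as in the theorem. The adjoint of $T$ has the same rank and the same diagonal, so we may assume that $p<2$. We claim that every tame $\phi$ on $\Gamma_j$ satisfies
\begin{equation}\label{chain}
\Big|\E\phi(\xi_j)-\frac1{\#\Gamma_j}\sum_{\xi\in\Gamma_j}\phi(\xi)\Big|\le\frac{10j\lambda}q .
\end{equation}
This is clear for $j=0$. Assume it for $j$, and let $\phi$ be tame on $\Gamma_{j+1}$. For each fixed matrix $A$, the function $\xi\mapsto\phi(A\pi_j(\xi))$ is tame on $\Gamma_j$. Its average is $\E_Y\phi(AY)$ with $Y$ uniform, because $\pi_j$ is onto. Applying \eqref{chain} to this function and averaging over $A$ gives
$$
|\E\phi(\xi_{j+1})-\E\phi(AY)|\le10j\lambda/q .
$$
Lemma \ref{L:step} now yields \eqref{chain} for $j+1$.

By Lemma \ref{L:tame}, we may use \eqref{chain} with $j=L$ and $\phi(\xi)=\langle Tw_\xi,w_\xi\rangle$. The sum of this function is $\tr T$. The operator $T$ has at most $\rank T$ nonzero eigenvalues, each of modulus at most $\lambda$. Therefore \eqref{L} and \eqref{big} give
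$$
\sum_\xi\mu(\xi)\phi(\xi)\le\frac{\lambda\rank T}{2^D}+\frac{10L\lambda}q\le\frac\lambda q+\frac{10\theta}q\le\frac1{40}+\frac14,
$$
which proves \eqref{half}.
\end{Proof}

\begin{cor}\label{C:uap}
Let $|1/p-1/2|\ge1/r$ and let $(n,\lambda)$ be $r$-admissible. There is a set of at most $n$ Walsh functions such that every operator on $L_p$ that fixes them and has norm at most $\lambda$ has rank larger than $R_r(n,\lambda)$. In particular, \eqref{uap} holds with $c=c_r/2$ for all large $n$ and all $1\le\lambda\le\ln n$.
\end{cor}

\begin{Proof}
Take the $w_\xi$ with $\mu(\xi)>0$. If $T$ fixes them, then for the restriction of $P_DT$ to $X_D$ the left side of \eqref{half} equals one. This gives the first claim. If $1\le\lambda\le\ln n$ and $n$ is large, then the pair is admissible and $3\le\theta\le(\ln n)^2$. Hence
\begin{equation}\label{loglog}
\ln\ln R_r(n,\lambda)\ge c_ru\ge\frac{c_r\ln n}{2\ln\ln n},
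\end{equation}
which is the second claim.
\end{Proof}

\subsection{Proofs of the two lemmas}

The first lemma is an elementary case of de Leeuw's restriction principle for multipliers \cite{dL}.

\medskip
\begin{Proof}[ of Lemma \ref{L:tame}]
Clearly $|\phi|\le\lambda$. Let $\tau_y$ be translation by $y\in\F_2^D$. The operator $\bar T:=2^{-D}\sum_y\tau_yT\tau_y$ has norm at most $\lambda$ and satisfies $\bar Tw_\xi=\phi(\xi)w_\xi$. Thus, if we write $\phi(\xi)=\sum_x\kappa(x)(-1)^{\xi\cdot x}$, then
$$
\bar Tf(y)=\sum_x\kappa(x)f(x+y).
$$
Let $h:\F_2^{D'}\to\F_2^D$ be additive, with transpose $h^\top$. Then
$$
\phi(h\zeta)=\sum_zk(z)(-1)^{\zeta\cdot z},\qquad k(z):=\sum_{h^\top x=z}\kappa(x).
$$
Let $f$ be the indicator function of $N:=\ker h^\top$. We have $\bar Tf(y)=k(h^\top y)$. Every point in the range of $h^\top$ has $\#N$ preimages, and $k$ vanishes off this range. Therefore
$$
\#N\sum_z|k(z)|^p=\sum_y|\bar Tf(y)|^p\le\lambda^p\sum_y|f(y)|^p=\lambda^p\,\#N,
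$$
which is \eqref{tame}.
\end{Proof}

\begin{Proof}[ of Lemma \ref{L:step}]
Let $B\in\F^{(r-1)\times r}$ and $C\in\F^{r\times r}$ be two more independent uniform matrices. We first compare $ABZ$ with $CZ$ for a fixed value of $Z$. This takes place in the space of $r\times r$ matrices, which is why $t$ plays no role.

Fix a nontrivial additive character $\chi$ of $\F$. The characters of $\F^{r\times r}$ are the functions $W\mapsto\chi(\tr VW)$ with $V\in\F^{r\times r}$. Since $W\mapsto WZ$ is additive,
$$
\phi(WZ)=\sum_Vk(V)\chi(\tr VW),\qquad\|k\|_{\ell_p}\le\lambda .
$$
The expectation of $\chi(\tr VC)$ is one for $V=0$ and zero otherwise. Averaging first over $B$, we also find
$$
\E\chi(\tr VAB)=\mathbb P(VA=0)=q^{-(r-1)\rank V}.
$$
A matrix of rank $j$ is the product of an $r\times j$ matrix and a $j\times r$ matrix, so there are at most $q^{2rj}$ of them. The assumption on $p$ says that the conjugate exponent satisfies $2r/p'\le r-2$. Applying H\"older's inequality for each rank gives
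\begin{equation}\label{square}
|\E\phi(ABZ)-\E\phi(CZ)|\le\lambda\sum_{j\ge1}q^{2rj/p'-(r-1)j}\le\lambda\sum_{j\ge1}q^{-j}\le\frac{2\lambda}q .
\end{equation}
This inequality remains true after averaging over $Z$.

A uniform matrix with $r$ columns and at most $r$ rows has dependent rows with probability at most $\sum_{i=0}^{r-1}q^{i-r}\le2/q$. For each fixed $C$ with independent rows, $CZ$ is distributed like $Z$. For each fixed $B$ with independent rows, $(A,BZ)$ is distributed like $(A,Y)$. Since $|\phi|\le\lambda$, it follows that
$$
|\E\phi(CZ)-\E\phi(Z)|\le\frac{4\lambda}q,\qquad|\E\phi(ABZ)-\E\phi(AY)|\le\frac{4\lambda}q .
$$
Adding these two estimates to \eqref{square} proves the lemma.
\end{Proof}

\section{Entropy does not bound the stable widths in $L_p$}\label{S:widths}

\subsection{From linear operators to Lipschitz maps}

An average of operators of small rank can have large rank, so Corollary \ref{C:uap} is not by itself enough to treat nonlinear maps. Inequality \eqref{half}, however, is linear in $T$ and survives averaging.

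\begin{lemma}\label{L:box}
Let $r,n,\lambda,D,\mu$ and $p$ be as in Theorem \ref{T:trace}. Suppose that the compact set $K\subset L_p$ contains a box
$$
Q=\Big\{\sum_{\xi\in\F_2^D}b_\xi w_\xi:\ |b_\xi|\le\sigma_\xi\Big\},
$$
where all $\sigma_\xi$ are positive, and $\sigma_\xi\ge\sigma>0$ on the support of $\mu$. If $\gamma^2\le\lambda$ and $m\le R_r(n,\lambda)$, then
$$
\delta^*_{m,\gamma}(K)_{L_p}\ge\sigma/2 .
$$
\end{lemma}

\begin{Proof}
Let $a,M$ be $\gamma$ Lipschitz for some norm on $\R^m$, and let $\eta$ be their error on $K$. The map $F:=P_D\circ M\circ a$ from $Q$ to $X_D$ is $\lambda$ Lipschitz, and $\|F(f)-f\|_{L_p}\le\eta$ on $Q$.

The box has nonempty interior in $X_D$. By Rademacher's theorem, both $a$ and $F$ are differentiable at almost every $f\in Q$. At such a point $\|F'(f)g\|_{L_p}\le\gamma\|a'(f)g\|_Y$ for all $g\in X_D$. Hence $F'(f)$ vanishes on the kernel of $a'(f)$ and has rank at most $m$. Its norm is at most $\lambda$, so \eqref{half} holds for $T=F'(f)$.

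Consider a segment that crosses $Q$ in the direction $w_\xi$. Between its endpoints, the Lipschitz function $\langle F(\cdot),w_\xi\rangle$ increases by at least $2\sigma_\xi-2\eta$. By Fubini's theorem, the average of $\langle F'(f)w_\xi,w_\xi\rangle$ over $Q$ is therefore at least $1-\eta/\sigma_\xi$. Averaging \eqref{half} over $Q$ gives $1-\eta/\sigma\le1/2$, as required.
\end{Proof}

The sides of $Q$ outside the support of $\mu$ may be arbitrarily short. They then contribute almost nothing to the entropy, but they still force the encoder to be stable in all directions of $X_D$.

\subsection{One model class for all $p\ne2$}

\begin{theorem}\label{T:widths}
The Walsh functions can be arranged in a sequence $(W_k)_{k\ge1}$ so that the compact convex sets $K_s$ in \eqref{Ks} have the following properties for every $s>0$.

\smallskip\noindent
{\rm(i)} For $1\le p\le\infty$, the Kolmogorov widths $d_n(K_s)_{L_p}$ and the entropy numbers $\e_n(K_s)_{L_p}$ are at most $C_sn^{-s}$.

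\smallskip\noindent
{\rm(ii)} If $p\ne2$ and $\gamma\ge1$, then for all sufficiently large $m$,
$$
(\ln m)^{-C_p(s+1)\ln\ln\ln m}\le\delta^*_{m,\gamma}(K_s)_{L_p}\le\bar\delta_{m,\gamma}(K_s)_{L_p}\le C_s(\ln m)^{-s}.
$$
{\rm(iii)} If $p\ne2$ and $1\le\gamma_m=m^{o(1)}$, then $\delta^*_{m,\gamma_m}(K_s)_{L_p}\ge m^{-o(1)}$.
\end{theorem}

\begin{Proof}
For each triple of integers $(r,i,j)$ such that $(2^j,2^i)$ is $r$-admissible, Theorem \ref{T:trace} provides a measure whose support is a set of at most $2^j$ Walsh functions. Admissibility forces $2\le r\le j$ and $0\le i\le j$. Let $\Lambda_J$ be the union of these supports over all triples with $j\le J$, together with the $2^J$ Walsh functions in $X_J$. The sets $\Lambda_J$ increase and exhaust the Walsh system, and
$$
\#\Lambda_J\le(2J^2+1)2^J\le4^J,\qquad J\ge7 .
$$
We order the Walsh functions so that every $\Lambda_J$ is an initial segment.

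Truncating the series in \eqref{Ks} after $n$ terms gives a uniform error of at most $n^{-s}/s$. This proves compactness and the bound on the Kolmogorov widths. By Carl's inequality (see \cite{C} and \cite[(1.4)]{CDPW}), the entropy numbers inherit any algebraic rate of the Kolmogorov widths, which completes (i).

The conditional expectation given $W_1,\dots,W_n$ has norm one and rank at most $2^n$. It fixes these $n$ functions, so its error on $K_s$ is at most $2n^{-s}/s$. Taking $n=\lfloor\log_2m\rfloor$ gives the upper bound in (ii).

For the lower bounds, fix $r$ with $|1/p-1/2|\ge1/r$. Let $(n,\lambda)$ be an $r$-admissible pair of powers of two with $n\ge2^7$. The support of the corresponding measure lies among the first $n^2$ terms of our sequence. Lemma \ref{L:box} therefore gives
\begin{equation}\label{master}
\delta^*_{m,\gamma}(K_s)_{L_p}\ge\tfrac12n^{-2(s+1)}\qquad\text{if }\gamma^2\le\lambda\text{ and }m\le R_r(n,\lambda).
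\end{equation}

For (ii), fix a power of two $\lambda\ge\gamma^2$ and put $v:=\ln\ln m$. Let $n$ be the least power of two with $\ln n\ge4c_r^{-1}v\ln v$. For large $m$, the pair $(n,\lambda)$ is admissible, $\lambda\le\ln n$, and $\ln\ln n\le2\ln v$. Then \eqref{loglog} shows that $R_r(n,\lambda)\ge m$. Since $n\le2(\ln m)^{4c_r^{-1}\ln\ln\ln m}$, the lower bound follows from \eqref{master}.

For (iii), fix $\tau>0$. Let $n$ and $\lambda$ be the least powers of two with $n\ge m^\tau$ and $\lambda\ge\gamma_m^2$. The number $u$ in \eqref{R} tends to infinity with $m$. So for large $m$ the pair is admissible, and
$$
\ln R_r(n,\lambda)=u^{-1}e^{c_ru}\ln n\ge\ln m .
$$
By \eqref{master}, the width is at least $\frac12(2m^\tau)^{-2(s+1)}$. As $\tau$ is arbitrary, (iii) follows.
\end{Proof}

Choosing $s>\alpha$ in (i) and (iii) rules out every polynomial weakening of \eqref{hilbert} in which the Lipschitz constants stay small.

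\begin{cor}
Let $p\ne2$, $\alpha\in\mathbb N$, $C>0$ and $\gamma_n=n^{o(1)}$. There is a compact convex symmetric set $K\subset L_p$ such that
$$
\delta^*_{n^\alpha,\gamma_n}(K)_{L_p}>Cn^\alpha\e_n(K)_{L_p}\qquad\text{for all large }n.
$$
\end{cor}

\section{Upper bounds in an arbitrary Banach space}\label{S:upper}

We now show that the situation changes once the Lipschitz constants may grow polynomially. The following theorem is the precise form of \eqref{new}.

\begin{theorem}\label{T:upper}
Let $K$ be a compact subset of a Banach space $X$, let $n\ge1$ and let $\e>\e_n(K)_X$. Put
$$
J:=\lceil\log_2(2+\e^{-1}\diam K)\rceil,\qquad\gamma:=400\sqrt n .
$$
Then, with an absolute integer constant $C$,
\begin{equation}\label{upper}
\bar\delta_{Cn^3J,\gamma}(K)_X\le400\,\e\qquad\text{and}\qquad\bar\delta_{26nJ,\gamma}(K)_X\le5000\,n\e .
\end{equation}
\end{theorem}

We use the Hilbert space result in the following form, which is established in the proof of \cite[Theorem 4.1]{CDPW} from the Johnson--Lindenstrauss lemma and Kirszbraun's theorem. If $\mathcal Z$ is a set of at most $2^k$ points in a Hilbert space $H$, then there are a $1$ Lipschitz map $\alpha:H\to\ell_2^{26k}$ and a $2$ Lipschitz map $N:\ell_2^{26k}\to H$ with
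\begin{equation}\label{JL}
\|h-N(\alpha(h))\|_H\le3\dist(h,\mathcal Z),\qquad h\in H .
\end{equation}
The next lemma transfers our problem to a Hilbert space, one scale at a time. We prove it after the theorem. We write $B(t,w)$ for the closed ball in $X$ with center $t$ and radius $w$.

\begin{lemma}\label{L:U}
Let $S\subset X$ be a nonempty set of at most $2^n$ points, and let $w\ge100\e$. There is a map $U$ from $X$ to the unit sphere of $\ell_2(S)$ with the following properties.

\smallskip\noindent
{\rm(i)} $U$ is $25n/w$ Lipschitz.

\smallskip\noindent
{\rm(ii)} If $t_0\in S$ and $\|f-t_0\|_X\le\e$, then $\sum_{t\in S\cap B(t_0,w)}U(f)_t^2\ge24/25$.

\smallskip\noindent
{\rm(iii)} $U(X)$ is covered by $2^{C_0n^3}$ balls of radius $1/50$, where $C_0=5000^2$.
\end{lemma}

\begin{Proof}[ of Theorem \ref{T:upper}]
Choose a set $S$ of at most $2^n$ points such that every $f\in K$ is within $\e$ of $S$. Let $w_j:=2^jw_0$, where $w_0:=100\e$ for the first inequality in \eqref{upper} and $w_0:=1250n\e$ for the second. In both cases we must reach the error $4w_0$.

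\medskip\noindent
{\bf Step 1: the encoder.} For $0\le j<J$, let $U_j$ be the map of Lemma \ref{L:U} at scale $w_j$. The set $U_j(K)$ lies within $1/50$ of a set $\mathcal Z_j$ of at most $2^k$ points. In the first case this holds with $k=C_0n^3$, by (iii). In the second it holds with $k=n$ and $\mathcal Z_j=U_j(S)$, by (i). Let $\alpha_j,N_j$ be the maps in \eqref{JL} for $\mathcal Z_j$. After composing with the metric projection, we may assume that $N_j$ takes values in the unit ball; \eqref{JL} still holds for unit vectors $h$.

Let $Y$ be the product of $J$ copies of $\ell_2^{26k}$, with the norm $\|y\|_Y:=\max_j\|y_j\|_2$. The encoder
$$
a(f):=\big(w_j\,\alpha_j(U_j(f))\big)_{0\le j<J}
$$
is $25n$ Lipschitz from $X$ to $Y$.

\medskip\noindent
{\bf Step 2: a local decoder at each scale.} For $y\in Y$ and $j<J$, let $h:=N_j(y_j/w_j)$, and let $\pi$ be the measure on $S$ with weights $\pi_t:=h_t^2$. Its total mass is at most one. Define
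$$
\omega_t:=\pi_t\Big(\pi\big(B(t,2w_j)\big)-\frac12\Big)_+,\qquad G_j(y):=\frac{\sum_t\omega_t\,t}{\sum_t\omega_t},
$$
whenever the denominator is positive. We claim that, for each $f\in K$, the map $G_j$ is defined on the ball
$$
\Omega_j(f):=\{y:\ \|y-a(f)\|_Y<w_j/50\},
$$
and that on this ball
\begin{equation}\label{local}
\|G_j(y)-f\|_X\le4w_j,\qquad\|G_j(y)-G_j(y')\|_X\le192\,\|y-y'\|_Y .
\end{equation}

Indeed, choose $t_0\in S$ within $\e$ of $f$. For $y\in\Omega_j(f)$ we have $\|h-U_j(f)\|_2\le2/50+3/50$. By (ii),
$$
\pi(B(t_0,w_j))\ge\big(\sqrt{24/25}-1/10\big)^2>3/4 .
$$
It follows that $\omega_t\ge\pi_t/4$ for $t\in B(t_0,w_j)$, and so $\|\omega\|_1\ge3/16$. If $\omega_t>0$, then $B(t,2w_j)$ has mass larger than $1/2$ and must meet $B(t_0,w_j)$. Thus $\omega$ is supported in $B(t_0,3w_j)$, which gives the first bound in \eqref{local}. For a second point $y'\in\Omega_j(f)$,
$$
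\|\omega-\omega'\|_1\le\tfrac32\|\pi-\pi'\|_1\le3\|h-h'\|_2\le6\|y-y'\|_Y/w_j .
$$
Normalizing $\omega$ and $\omega'$ multiplies this bound by at most $2\cdot16/3$. Passing to the barycenters multiplies it by at most $3w_j$. This gives the second bound.

We complete the family by letting $G_J$ be a constant map with value in $K$. Since $w_J\ge\diam K$, it satisfies \eqref{local} on all of $Y$.

\medskip\noindent
{\bf Step 3: gluing the scales.} We use a partition of unity of Whitney type, as in the extension theorems of \cite{JLS,LN}. Let $\Delta(y):=\dist(y,a(K))$ and $\tau_j:=w_j/200$. Let $\varphi_0,\dots,\varphi_J$ be the piecewise linear hat functions with nodes $\tau_0,\dots,\tau_J$, extended by $\varphi_0=1$ on $[0,\tau_0]$ and $\varphi_J=1$ on $[\tau_J,\infty)$. They sum to one, and $\varphi_j$ is $400/w_j$ Lipschitz. For $j<J$, the function $\varphi_j$ is supported in $[0,w_j/100]$. Hence
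$$
M(y):=\sum_{j=0}^J\varphi_j(\Delta(y))\,G_j(y)
$$
is defined on all of $Y$, with the terms of coefficient zero omitted.

Fix $y_0\in Y$ and choose $f\in K$ with $\|y_0-a(f)\|_Y=\Delta(y_0)$. In a small neighborhood of $y_0$, only those $j$ contribute for which $\Delta(y_0)$ lies in the support of $\varphi_j$. There are at most three of them, and for each of them \eqref{local} holds near $y_0$ with this $f$. From the identity $M-f=\sum_j\varphi_j(\Delta)(G_j-f)$, the Lipschitz constant of $M$ near $y_0$ is at most $3(192+1600)<6000$. Since $Y$ is convex, $M$ is $6000$ Lipschitz on $Y$.

The product of the Lipschitz constants of $a$ and $M$ is at most $150000\,n\le\gamma^2$. Finally, for $f\in K$ we have $M(a(f))=G_0(a(f))$, so the error is at most $4w_0$ by \eqref{local}.
\end{Proof}

It remains to construct $U$. We take it from the equilibrium of a zero-sum game regularized by entropy, known in game theory as a logit quantal response equilibrium \cite{MP}. The target $f$ affects the strategy of the first player only through that of the second. This allows us to prove (iii) by Maurey's sampling argument \cite{P}.

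\medskip
\begin{Proof}[ of Lemma \ref{L:U}]
Put $\beta:=100n$ and $\psi_f(t):=\min\{1,\|f-t\|_X/w\}$ for $f\in X$ and $t\in S$. Let $A$ be the symmetric matrix with entries $A(s,t):=\psi_s(t)$, $s,t\in S$. For probability vectors $\rho,\nu$ on $S$, define
$$
\mathcal L_f(\rho,\nu):=\beta\langle\nu,A\rho-\psi_f\rangle+\mathcal H(\nu)-\mathcal H(\rho),
$$
where the inner product is that of $\ell_2(S)$ and $\mathcal H(\rho):=-\sum_t\rho_t\ln\rho_t\in[0,n]$. This function is continuous, strictly convex in $\rho$ and strictly concave in $\nu$. By the minimax theorem it has a unique saddle point $(\rho,\nu)$. The conditions for optimality in each variable are
\begin{equation}\label{eq}
\ln\rho=-\beta A\nu+{\rm const},\qquad\ln\nu=\beta(A\rho-\psi_f)+{\rm const}.
\end{equation}
We define $U(f):=\sqrt\rho$.

To prove (i), let $(\rho',\nu')$ be the saddle point for $f'$. When we use \eqref{eq}, the terms containing $A$ cancel, and we obtain
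$$
\langle\rho-\rho',\ln\rho-\ln\rho'\rangle+\langle\nu-\nu',\ln\nu-\ln\nu'\rangle=-\beta\langle\nu-\nu',\psi_f-\psi_{f'}\rangle .
$$
Write $x:=\|\sqrt\rho-\sqrt{\rho'}\|_2$, $y:=\|\sqrt\nu-\sqrt{\nu'}\|_2$ and $d:=\|f-f'\|_X/w$. We have $\|\nu-\nu'\|_1\le2y$, and $(b-b')(\ln b-\ln b')\ge4(\sqrt b-\sqrt{b'})^2$ for all $b,b'>0$. Therefore
$$
4x^2+4y^2\le2\beta dy\le4y^2+\beta^2d^2/4 .
$$
Thus $x\le\beta d/4$, which is (i).

For (ii), let $e$ be the unit mass at $t_0$. The saddle point property gives $\mathcal L_f(\rho,e)\le\mathcal L_f(e,\nu)$. Both $\psi_f(t_0)$ and $\|Ae-\psi_f\|_\infty$ are at most $\e/w$, so this inequality implies
$$
\sum_t\rho_t\psi_{t_0}(t)\le\frac{2\e}w+\frac{2n}\beta\le\frac1{25}.
$$
Since $\psi_{t_0}=1$ outside $B(t_0,w)$, we obtain (ii).

For (iii), let $k:=(50\beta)^2$ and draw $s_1,\dots,s_k$ independently from $\nu$. Put
$$
\zeta_t:=\frac1k\sum_{i=1}^kA(s_i,t)-(A\nu)_t,\qquad g_t:=\sqrt{\rho_t}\,e^{-\beta\zeta_t/2}.
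$$
The entries of $A$ lie in $[0,1]$, so Hoeffding's lemma gives $\E e^{-\beta\zeta_t}\le e^{\beta^2/(8k)}$. Jensen's inequality gives $\E e^{-\beta\zeta_t/2}\ge1$. Hence
$$
\E\|g-\sqrt\rho\|_2^2\le e^{\beta^2/(8k)}-1\le\frac{\beta^2}{4k}=10^{-4}.
$$
For some sample, then, $\|g-\sqrt\rho\|_2\le1/100$, and the unit vector $g/\|g\|_2$ is within $1/50$ of $U(f)$. By \eqref{eq}, the vector $g$ is proportional to $\exp\big(-\frac\beta{2k}\sum_iA(s_i,\cdot)\big)$. So $g/\|g\|_2$ depends only on the sample and not on $f$. There are at most $2^{nk}=2^{C_0n^3}$ samples, and (iii) follows.
\end{Proof}

\subsection{How fast must the Lipschitz constants grow?}

The order $\sqrt n$ in Theorem \ref{T:upper} is optimal up to a factor $\sqrt{\ln n}$. Indeed, Naor \cite{N} proved that there are $c>0$ and, for every $N$, a connected graph on $N$ vertices with the following property: a normed space into which its path metric embeds with distortion $d$ has dimension at least $cN^{c/d}$. Let $K\subset L_\infty$ be an isometric copy of this graph with $N=2^n$, so that $\e_n(K)=0$. If a $\gamma$ Lipschitz pair has error at most $1/4$ on $K$, then its encoder is an embedding of distortion at most $2\gamma^2$. For any number of parameters that is polynomial in $n$, this forces
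$$
\gamma\ge c'\sqrt{n/\ln n}.
$$
For large $n$, this applies to both inequalities in \eqref{upper} with $\e=n^{-2}$.

If we ask only for some algebraic rate, the answer is the following dichotomy.

\begin{cor}
{\rm(i)} Let $b>0$. In every Banach space, $\e_n(K)_X=O(n^{-s})$ implies
$$
\bar\delta_{m,m^b}(K)_X=O\big(m^{-s\min\{b,1/4\}}\big).
$$
{\rm(ii)} Let $\gamma_m=m^{o(1)}$ and $p\ne2$. There is no $s>0$ for which $\e_n(K)_{L_p}=O(n^{-s})$ implies an algebraic rate of decay of $\delta^*_{m,\gamma_m}(K)_{L_p}$.
\end{cor}

\begin{Proof}
For (i), apply the first inequality in \eqref{upper} with $n=\lfloor m^{\min\{b,1/4\}}\rfloor$ and with $\e$ a large constant multiple of $n^{-s}$. Then $J=O(\ln n)$, so $Cn^3J\le m$ and $400\sqrt n\le m^b$ for large $m$. Part (ii) follows from Theorem \ref{T:widths}.
\end{Proof}

\section{Conclusion}

Among the $L_p$ spaces, entropy is a valid benchmark for approximation with bounded Lipschitz constants only when $p=2$. For other $p$, a positive result has to use properties of the model class beyond its entropy and its Kolmogorov widths.

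Two quantitative questions are not settled here. We do not know whether the factor $\ln\ln n$ in \eqref{uap} can be removed. It appears because each of the $L$ steps in the proof of Theorem \ref{T:trace} must have an error of order $1/L$, so we have not shown that $k_p(n,\lambda)$ is fully exponential. We also do not know the smallest power of $n$ that can replace $n^3$ in Theorem \ref{T:upper}.

\begin{thebibliography}{99}
\bibitem{B} J. Bourgain, {\it A remark on the behaviour of $L^p$-multipliers and the range of operators acting on $L^p$-spaces}, Israel J. Math. {\bf79} (1992), 193--206.
\bibitem{C} B. Carl, {\it Entropy numbers, $s$-numbers, and eigenvalue problems}, J. Funct. Anal. {\bf41} (1981), 290--306.
\bibitem{CDPW} A. Cohen, R. DeVore, G. Petrova, P. Wojtaszczyk, {\it Optimal stable nonlinear approximation}, Found. Comput. Math. {\bf22} (2022), 607--648; arXiv:2009.09907.
\bibitem{E} P. Enflo, {\it A counterexample to the approximation problem in Banach spaces}, Acta Math. {\bf130} (1973), 309--317.
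\bibitem{FJS} T. Figiel, W. B. Johnson, G. Schechtman, {\it Factorizations of natural embeddings of $\ell_p^n$ into $L_r$, I}, Studia Math. {\bf89} (1988), 79--103.
\bibitem{GK} G. Godefroy, N. J. Kalton, {\it Lipschitz-free Banach spaces}, Studia Math. {\bf159} (2003), 121--141.
\bibitem{GO} G. Godefroy, N. Ozawa, {\it Free Banach spaces and the approximation properties}, Proc. Amer. Math. Soc. {\bf142} (2014), 1681--1687.
\bibitem{JLS} W. B. Johnson, J. Lindenstrauss, G. Schechtman, {\it Extensions of Lipschitz maps into Banach spaces}, Israel J. Math. {\bf54} (1986), 129--138.
\bibitem{LS} V. Lafforgue, M. de la Salle, {\it Noncommutative $L^p$-spaces without the completely bounded approximation property}, Duke Math. J. {\bf160} (2011), 71--116.
\bibitem{LN} J. R. Lee, A. Naor, {\it Extending Lipschitz functions via random metric partitions}, Invent. Math. {\bf160} (2005), 59--95.
\bibitem{dL} K. de Leeuw, {\it On $L_p$ multipliers}, Ann. of Math. {\bf81} (1965), 364--379.
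\bibitem{MP} R. D. McKelvey, T. R. Palfrey, {\it Quantal response equilibria for normal form games}, Games Econom. Behav. {\bf10} (1995), 6--38.
\bibitem{N} A. Naor, {\it A spectral gap precludes low-dimensional embeddings}, arXiv:1611.08861.
\bibitem{PR} A. Pe{\l}czy\'nski, H. P. Rosenthal, {\it Localization techniques in $L^p$ spaces}, Studia Math. {\bf52} (1975), 263--289.
\bibitem{P} G. Pisier, {\it Remarques sur un r\'esultat non publi\'e de B. Maurey}, S\'eminaire d'Analyse Fonctionnelle 1980--1981, Exp. V, \'Ecole Polytechnique.
\end{thebibliography}
\end{document}
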